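# Connected Envy-Free Cake Cutting Is PPAD-Hard for Constant Envy

Claude

*Autonomous unpublished manuscript*

## Abstract

Kawase, Roy and Sanpui proved that finding a connected $\varepsilon$-envy-free division of a cake among $n$ agents with additive valuations is PPAD-complete for $\varepsilon=\Theta(n^{-4})$. They left the case of constant $\varepsilon$ open. We prove PPAD-completeness for an absolute constant $\varepsilon>0$, even when every valuation is uniform on two intervals. For densities bounded by $D\ge2$, we prove hardness at $\varepsilon=\Theta(\min\{1,D/n\})$. For chores, we prove hardness at $\varepsilon=\Theta(1/n)$. In all three cases, polynomial-time algorithms match these bounds up to a constant factor.

## 1. Introduction

Each of $n$ agents has an additive valuation $V_i$ on $[0,1]$ with $V_i([0,1])=1$, given by an explicit rational piecewise-constant density. A *connected allocation* partitions the whole cake into $n$ intervals, possibly of length zero, and gives one interval $X_i$ to each agent $i$. The order of the agents is part of the solution. The allocation is *$\varepsilon$-envy-free* ($\varepsilon$-EF) if $V_i(X_i)\ge V_i(X_j)-\varepsilon$ for all $i,j$. For *chores*, the agents have normalized costs $C_i$, and we require $C_i(X_i)\le C_i(X_j)+\varepsilon$. We use the same terms for unnormalized valuations and costs.

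### Previous results

Connected envy-free allocations always exist [Str80, Su99]. In polynomial time, Goldberg, Hollender and Suksompong [GHS20] achieve $\varepsilon=1/3$, and Barman and Kulkarni [BK23] achieve $\varepsilon=1/4+o(1)$.

The best previous hardness result for this problem is due to Kawase, Roy and Sanpui [KRS26]. They prove PPAD-completeness for $\varepsilon=\Theta(n^{-4})$, for goods and for chores, with densities that take two values $\lambda,2\lambda$ and have at most six breakpoints.

Mackenzie and Suzuki [MS26] subsequently proved PPAD-completeness for thirteen additive agents. Their result uses succinctly described valuations and $\varepsilon$ given in binary, so it does not address constant $\varepsilon$. They and Filos-Ratsikas, Hollender, Latifian and Tyrovolas [FHLT26] also gave efficient algorithms for five agents.

The open questions in [KRS26, Section 6] include the following.

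1. What is the complexity for fixed $\varepsilon$?
2. What is the complexity for piecewise-uniform valuations supported on two intervals each?
3. For bounded densities, can one close the gap between hardness at $\Theta(n^{-4})$ and the guarantee $\Theta(1/n)$ of equal division?

### New results

We answer the first question for all sufficiently small constants, and we settle the other two.

**Theorem 1.** *For $\varepsilon=10^{-24}$, finding a connected $\varepsilon$-EF allocation is PPAD-complete, even if every valuation is the uniform distribution on a union of two intervals.*

Thus, unless $\mathrm{PPAD}\subseteq\mathrm{FP}$, there is no polynomial-time approximation scheme for additive envy. The same holds for multiplicative envy, since $V_i(X_i)\ge(1-\varepsilon)V_i(X_j)$ implies additive envy at most $\varepsilon$.

Theorem 1 is the case $q=\beta=1$ of the following statement.

**Theorem 2.** *Fix an integer $q\ge1$. Let $\beta=\beta(n)\in[1/q,1]$ be rational and computable in time polynomial in $n$. Finding a connected $\varepsilon$-EF allocation is PPAD-complete for*
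$$\varepsilon=\frac{10^{-24}q^{-3}}{1+(1-\beta)n},$$
*even if every density equals $\lambda$ on a union of two intervals and $(1-\beta)\lambda$ elsewhere, with $\lambda$ common to all agents.*

Taking $\beta=1/2$ strictly strengthens the main theorem of [KRS26]. The two density values still have ratio two, the number of breakpoints drops from six to four, and $\varepsilon$ grows from $\Theta(n^{-4})$ to $\Theta(1/n)$.

**Corollary 3.** *For every $D_0>1$ there is $\gamma>0$ with the following property. Let $D=D(n)\ge D_0$ be rational and computable in time polynomial in $n$. For densities at most $D$, the problem is PPAD-complete for $\varepsilon=\gamma\min\{1,D/n\}$ and solvable in polynomial time for $\varepsilon=\min\{1,D/n\}$.*

**Theorem 4.** *For chores, finding a connected $\varepsilon$-EF allocation is PPAD-complete for $\varepsilon=10^{-11}/n$. This holds even if the cost density of each agent $i$ takes values in some set $\{\lambda_i,2\lambda_i\}$ and has $O(1)$ breakpoints.*

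This order is optimal, because the classical moving-knife procedure achieves $\varepsilon=1/n$ for arbitrary additive costs (Section 4).

For $m$ indivisible goods on a path, an allocation is *EF$c$* if any envy disappears after removing at most $c$ goods from the envied bundle.

**Corollary 5.** *Let $c=c(n)\ge1$ be a polynomially bounded, polynomial-time computable integer. Finding a connected EF$c$ allocation is PPAD-complete, even for binary additive valuations in which each good is valued by exactly one agent and each agent values exactly $10^{24}(c+2)$ goods.*

So the problem is hard with $m=O(cn)$ goods, whereas it is trivial for $m\le cn$. The reduction in [KRS26] uses $\Theta(cn^5)$ goods.

### The idea of the proof

Like [KRS26], we reduce from threshold games. Their reduction equalizes prices along a cycle through all agents, so errors accumulate with $n$. Ours uses local counting instead.

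Agents come in constant-size groups called *colors*. The agents of one color share a long *home* interval, and each also values one short block of a common *track*. Those who get no piece of the track must split the home almost equally. Hence the length of a color's pieces records how many track pieces that color owns.

The cuts in the track form a walk whose steps are these lengths, all close to a constant $B$. We compute with the position of the walk modulo $B$. A few steps of the input colors shift this position, and the shift decides whether the output color receives many pieces or few.

We cannot control where the walk enters a gadget. We therefore insert sections that push it toward $0$ modulo $B$ when followed to the right, and toward $B/2$ when followed to the left. The gadget works in both directions, so at most one of its ten copies can fail. Repeating a gadget to tolerate a faulty copy is a standard device; see, for example, [FG18].

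### Results we use

A *threshold game* [PP21] is a directed graph whose vertices are called players. A vector $z$ with entries in $[0,1]$ is a *$\delta$-equilibrium* if, for every player $v$,
$$\sum_{u\to v}z_u<\tfrac12-\delta\ \Rightarrow\ z_v\ge1-\delta,\qquad \sum_{u\to v}z_u>\tfrac12+\delta\ \Rightarrow\ z_v\le\delta .$$

**Theorem A** [DFHM24, Theorem 4.23]. *For every constant $0\le\delta<1/6$, finding a $\delta$-equilibrium is PPAD-complete, even if all indegrees and outdegrees are at most two.*

**Theorem B** ([DQS12, FHHH26]; [KRS26, Lemmas 3 and 12, Proposition 13]). *Finding a connected $\varepsilon$-EF allocation is in PPAD for explicit rational piecewise-constant valuations or costs. So is finding a connected EF1 allocation of goods on a path with additive valuations.*

By Theorem B, only hardness needs proof. Throughout, we fix a threshold game with indegrees and outdegrees at most two, and we take $\delta=1/8$.

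## 2. Encoding the game in a walk

Fix an integer $q\ge1$ and a sign $\sigma\in\{1,-1\}$. We use $\sigma=1$ for goods and $\sigma=-1$ for chores. Put
$$r=20q,\qquad k=200r,\qquad M=200k,\qquad N=10M,\qquad B=2N .$$
Thus $N=2000k$ and $B=4000k=1.6\cdot10^7q$. The *phase* of a real number $\theta$ is $\sigma\theta \bmod B$. We write $\|\theta\|$ for the distance from $\theta$ to the nearest multiple of $B$.

### 2.1 The track

The track is an interval $[0,T)$ made of consecutive *stages* of length $B$. Each stage consists of two half-open *cells* of length $B/2$. Every cell has a *label*, which is either a player or one of the constants $-2$, $2$, $\frac72$.

A stage has type $(\alpha,\alpha')$ if its cell containing the phases in $(0,B/2)$ has label $\alpha$ and its other cell has label $\alpha'$. We write $(\alpha,\alpha')^j$ for $j$ consecutive stages of this type.

Let $v$ be a player with in-neighbors $u,u'$. Replace each missing in-neighbor by the constant label $-2$. Define the following sections.

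- A *rod* labeled $\alpha$ is $(\alpha,\alpha)^k$.
- A *reader* of $v$ consists of three consecutive rods, labeled $u$, $u'$ and $\frac72$.
- A *counter* of $v$ is $(2,v)^M$.
- A *module* of $v$ is a reader, then a counter, then another reader.
- A *pin* is $(-2,2)^B$.
- The *gate* of $v$ consists of ten modules of $v$, with a pin between each two consecutive modules.

The track is the concatenation of the gates of all players.

A player occurs as a label in its own ten counters and in at most $2\cdot10\cdot2=40$ rods. It therefore labels at most $N+80k=1.04N$ cells.

### 2.2 Consistent walks

A *walk* is a sequence $\theta_0<\dots<\theta_J$ with $0\le\theta_0\le B+4$ and $\theta_{J-1}<T\le\theta_J$. Define $d_j$ by
$$\theta_{j+1}-\theta_j=B+\sigma d_j\qquad(0\le j<J).$$
Step $j$ then adds $d_j$ to the phase.

A point $\theta_j$ with $j<J$ is *near* a label $\alpha$ if it is within distance $r$ of a cell labeled $\alpha$. It is *deep* in $\alpha$ if $\alpha$ is the only label it is near.

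Given numbers $z_v\ge0$ for the players, define the *drift* of a label by $x(v)=z_v-2$ for a player $v$, and by $x(\alpha)=\alpha$ for a constant $\alpha$. The walk is *consistent with $z$* if the following conditions hold.

- **(W1)** $|d_j|\le4$ for all $j<J$.
- **(W2)** If $\theta_j$ is deep in $\alpha$, then $|d_j-x(\alpha)|\le0.03$.
- **(W3)** For every player $v$, the number $Nz_v$ is at least the number of points deep in $v$ and at most the number of points near $v$.

**Lemma 6.** *If some walk is consistent with $z$, then $(\min\{z_v,1\})_v$ is a $1/8$-equilibrium.*

*Proof.* For a section $[a,a')$ of the track, its *entry* is the first point of the walk that is at least $a$. Its *exit* is the first point that is at least $a'$. The exit of one section is the entry of the next.

**Counting points.** Suppose that a section has $j$ stages and contains $p$ points. By (W1), the distance from its entry to its exit is within $B+4$ of $jB$. This distance also lies in $[p(B-4),p(B+4)]$. Hence $|p-j|\le1$ whenever $4(j+3)<B$, which covers rods, counters and modules. The same comparison shows that a pin contains at least $B/2$ points.

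A module has $206k$ stages. Therefore
$$\text{the sum of $|d_j|$ over a module is at most }4(206k+1)<B/4-r-4. \tag{1}$$

Fix a player $v$. A point near $v$ lies in, or within distance $r$ of, a counter of $v$ or a rod labeled $v$. Thus
$$\text{at most }20+40(k+3)\le41k\text{ points near $v$ lie outside the counters of $v$.} \tag{2}$$
By (W3), $Nz_v\le10(M+1)+41k$, so $z_v\le1.1$. This holds for every player. In particular, by (W2), a step from a point deep in a player label has $d_j<0$.

**Readers.** Let $\Delta=\sum_{u\to v}z_u-\frac12$. The drifts of the three rods in a reader of $v$ sum to $\Delta$.

A rod labeled $\alpha$ contains between $k-1$ and $k+1$ points, and all but at most two are deep in $\alpha$. Since $|x(\alpha)|\le3.5$, the sum of $d_j$ over the rod differs from $kx(\alpha)$ by at most
$$3.5+2\cdot8+0.03(k+1)\le0.03k+20 .$$
So a reader changes the phase by $k\Delta$, up to an error of $0.09k+60$. Since $k/8-0.09k-60=7r-60\ge4r$, we obtain:
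$$\text{if }|\Delta|>\tfrac18,\text{ a reader moves the phase by more than $4r$, in the direction of the sign of }\Delta. \tag{3}$$

**Pins.** Consider a point $\theta_j$ in a pin. If $r<\|\theta_j\|<B/2-r$, then it is deep in the label of its cell, and (W2) gives $\|\theta_{j+1}\|\le\|\theta_j\|-1$. If $\|\theta_j\|\le r$, then $\|\theta_{j+1}\|\le r+4$. A pin contains at least $B/2$ points. Hence, if its entry satisfies $\|\theta\|<B/2-r$, then its exit satisfies $\|\theta\|\le r+4$.

Call a module *forward* if its entry satisfies $\|\theta\|\le r+4$. Call it *backward* if its exit satisfies $\|\theta\|\ge B/2-r$. We have just shown that if a module is not backward, then the next module of the same gate is forward. By (1), a forward module is not backward. So all modules of a gate after the first non-backward one are forward. At least nine modules of $v$ are therefore forward or backward.

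**Counters.** We claim that the following holds in every forward or backward module of $v$:

- if $\Delta<-1/8$, every point of the counter is deep in $v$;
- if $\Delta>1/8$, every point of the counter is deep in the constant label $2$.

First take a forward module. By (1), its phases have representatives $\varphi_j\in(-B/4,B/4)$, with $\varphi_{j+1}=\varphi_j+d_j$. By (3), at the entry of the counter we have $|\varphi_j|>r$, and $\varphi_j$ has the sign of $\Delta$. A point of the counter with $\varphi_j<-r$ is deep in $v$, so $\varphi_{j+1}<\varphi_j$. A point of the counter with $\varphi_j>r$ is deep in $2$, so $\varphi_{j+1}>\varphi_j$. The claim follows by induction.

Now take a backward module. By (1), its phases can be written as $B/2+\psi_j$ with $\psi_j\in(-B/4,B/4)$. At the exit of the module, $|\psi_j|\le r$. Apply (3) to the second reader. At the exit of the counter we get $|\psi_j|>3r$, with sign opposite to that of $\Delta$.

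Let $\theta_j$ lie in the counter. If $\psi_{j+1}>3r$, then $\psi_j>r$ by (W1). So $\theta_j$ is deep in $v$, and $\psi_j>\psi_{j+1}>3r$. Likewise, if $\psi_{j+1}<-3r$, then $\theta_j$ is deep in $2$, and $\psi_j<\psi_{j+1}<-3r$. The claim follows by backward induction.

**Conclusion.** If $\Delta<-1/8$, then (W3) gives $Nz_v\ge9(M-1)$, so $z_v\ge7/8$. If $\Delta>1/8$, then at most one counter of $v$ contains points near $v$. By (2) and (W3),
$$Nz_v\le M+1+41k\le242k<N/8 .$$

Finally, let $\bar z_u=\min\{z_u,1\}$. If $\sum_{u\to v}\bar z_u<3/8$, then no term was truncated, so $\Delta<-1/8$. If $\sum_{u\to v}\bar z_u>5/8$, then $\Delta>1/8$. Thus $\bar z$ is a $1/8$-equilibrium. ∎

## 3. Goods

### 3.1 The instance

Take $\sigma=1$, $\beta\in[1/q,1]$, $\eta=1/100$ and $\Lambda=NB^2$.

**Colors.** Partition the cells into *colors*. All cells labeled by a player $v$ form one color, also called $v$. Each cell with a constant label forms a color by itself. Let $c_h$ be the number of cells of color $h$. Put $b_h=-2$ if $h$ is a player, and otherwise let $b_h$ be its constant label.

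**The cake.** Each color $h$ has a *home* $H_h$, an interval of length $\Lambda$. The homes are placed consecutively, with the last one ending at $0$. The cell $[a,a+B/2)$ has the *block* $[a,\,a+3B/2+5]$. Blocks overlap one another. The cake is the union of all homes and blocks, an interval with right end $T+B+5$.

**Agents.** There are $K_h=N(B-b_h)$ agents of color $h$. Split them into $c_h$ *teams*, one for each cell of color $h$, with at least six agents in each team. This is possible because $c_h\le1.04N$.

For an agent $i$ of color $h$, let $I_i$ be the block of her team's cell, and let $S_i=H_h\cup I_i$. Her density is $1$ on $S_i$ and $1-\beta$ elsewhere. Writing $|\cdot|$ for length, her unnormalized valuation is
$$U_i(P)=|P|-\beta|P\setminus S_i|=(1-\beta)|P|+\beta|P\cap S_i| .$$

**Decoding.** Given an allocation, let $e_h$ be the number of pieces that start in $[0,T)$ and are owned by agents of color $h$. Put $z_v=e_v/N$ for each player $v$.

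### 3.2 Envy-freeness forces a consistent walk

**Lemma 7.** *In every connected $\eta$-EF allocation for the valuations $U_i$, the cuts from the first one that is at least $0$ to the first one that is at least $T$ form a walk consistent with $z$.*

*Proof.* Taking maxima over the pieces $P$ of the allocation, put
$$t_h=\max_P|P\cap H_h|,\qquad \tau_i=\max_PU_i(P).$$
Every agent $i$ of color $h$ satisfies
$$|X_i|\ge U_i(X_i)\ge\tau_i-\eta\ge t_h-\eta. \tag{4}$$

**Step 1: no piece is short.** Let $\mathcal B$ be the set of colors with $t_h<B-3$. For $h\in\mathcal B$, the number of positive-length pieces contained in $H_h$ is at least
$$\frac{\Lambda}{B-3}-2>N(B+3)-2>K_h .$$
An agent whose color is outside $\mathcal B$ values such a piece at most $(1-\beta)(B-3)<B-3-\eta$. By (4), she does not own it.

If $\mathcal B$ were nonempty, the agents with colors in $\mathcal B$ would therefore own more pieces than there are such agents. Hence $t_h\ge B-3$ for all $h$. By (4), every agent satisfies
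$$|X_i|\ge U_i(X_i)\ge B-4. \tag{5}$$

**Step 2: every agent stays at her home or block.** Say that a piece *meets* a set if their intersection has positive length. By (5), a block meets at most three pieces. A home meets at most two pieces that it does not contain. Call agent $i$ *local* if $X_i$ meets $S_i$. We use two observations.

(a) *If all members of the team of an agent $i$ of color $h$ are local, then $\tau_i\le t_h+\eta$.* The team has at least six members, so one of them owns a piece contained in $H_h$. That piece has length at most $t_h$, and its owner has the same valuation as $i$.

(b) *If all agents of color $h$ are local, then $t_h\le B+3.6$.* At least $K_h-3c_h-2\ge N(B-3.55)$ of them own pieces contained in $H_h$. By (4), $t_h-\eta\le B^2/(B-3.55)\le B+3.56$.

Let $\tau^*=\max_i\tau_i$. By (5), every piece $P$ has length at least $B/4$ inside a single home or block. Indeed, if $P$ starts at or after $0$, then its initial segment of length $B/2$ lies in one block. Otherwise that segment is covered by two consecutive homes, or by the last home and the first block. Consequently
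$$(1-\beta)|P|\le\tau^*-\beta B/4\le\tau^*-8 .$$
An agent who is not local thus has $U_i(X_i)\le\tau^*-8$. By (4), every agent with $\tau_i\ge\tau^*-7$ is local.

Take an agent attaining $\tau^*$, and let $h$ be her color. Her whole team is local, so (a) gives $t_h\ge\tau^*-\eta$. Every agent $i$ of color $h$ has $\tau_i\ge t_h$ and is therefore local. Now (b) gives $\tau^*\le B+4$.

By Step 1, every agent has $\tau_i\ge B-3\ge\tau^*-7$. So all agents are local, and every agent $i$ of any color $h$ satisfies
$$\tau_i\le t_h+\eta\le B+4. \tag{6}$$

**Step 3: pieces in the track.** For $y\in[0,T)$, the block of the cell containing $y$ contains $[y,y+B+5]$. By (6), no piece has length more than $B+4$ inside a block. Hence there is a cut in $[0,B+4]$. Also, every piece that starts in a cell lies in that cell's block and has length at most $B+4$. Together with (5), this shows that the cuts in the statement form a walk $\theta_0,\dots,\theta_J$ satisfying (W1).

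Let $P_j=[\theta_j,\theta_{j+1}]$. Suppose that it starts in a cell of color $h$ and is owned by an agent $i$ of color $g$. The team of the starting cell values $P_j$ at its full length. So (4) and (6) give
$$t_g-\eta\le|P_j|\le t_h+\eta. \tag{7}$$

The piece $P_j$ meets no home, so $\beta|P_j\setminus I_i|=|P_j|-U_i(P_j)\le8$. Thus $|P_j\setminus I_i|\le8q$. If the cell of $i$ is $[a,a+B/2)$, this inequality and $|P_j|\ge B-4$ imply
$$a-8q\le\theta_j\le a+B/2+9+8q .$$
Therefore
$$\theta_j\text{ is within distance $r$ of the cell of the owner of }P_j. \tag{8}$$
So $P_j$ is owned by color $v$ whenever $\theta_j$ is deep in $v$, and only if $\theta_j$ is near $v$. This proves (W3).

**Step 4: counting in a home.** Let $p_h$ be the number of pieces contained in $H_h$ and owned by color $h$. By locality, a piece of color $h$ that is counted by neither $p_h$ nor $e_h$ is of one of three kinds:

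- it meets $H_h$ without being contained in it (at most two pieces);
- it has $0$ in its interior (at most one piece);
- it starts at or after $T$ (at most one piece).

Each piece counted by $e_h$ meets a block of color $h$. Hence
$$K_h-e_h-4\le p_h\le K_h-e_h,\qquad e_h\le3c_h. \tag{9}$$

Let $x_h$ be the drift of the label of color $h$. For a player, $x_h=b_h+e_h/N$. For any other color, $x_h=b_h$ and $e_h\le3$. In both cases,
$$-2\le x_h\le3.5,\qquad |x_h-b_h-e_h/N|\le3/N. \tag{10}$$

By locality, every piece contained in $H_h$ is owned by color $h$. Thus (4) and the definition of $t_h$ give
$$p_h(t_h-\eta)\le\Lambda\le(p_h+2)\,t_h .$$
By (9) and (10), both $p_h$ and $p_h+2$ have the form $N(B-y)$ with $|y-x_h|\le7/N$. For such $y$, the quantity
$$\frac{\Lambda}{N(B-y)}=B+y+\frac{y^2}{B-y}$$
differs from $B+x_h$ by at most $7/N+16/(B-4)<\eta$. We conclude that
$$|t_h-B-x_h|\le2\eta. \tag{11}$$

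Suppose that $\theta_j$ is deep in $\alpha$. By (8), both colors $g$ and $h$ in (7) have label $\alpha$. Then (7) and (11) give $|d_j-x(\alpha)|\le3\eta=0.03$. This is (W2). ∎

### 3.3 Proofs of the results for goods

*Proof of Theorems 1 and 2.* For fixed $q$, the number $n=\sum_hK_h$ of agents is linear in the number of players. It does not depend on $\beta$, so we may take $\beta=\beta(n)$. The instance is computable in polynomial time.

The homes have total length at most $nB^2/(B-4)$, and there are at most $n/6$ cells. Hence the cake has length $L\le2Bn$. All agents have the same total value
$$Z=(1-\beta)L+\beta(\Lambda+3B/2+5)\le2\Lambda\bigl(1+(1-\beta)n\bigr).$$
Rescale the cake to $[0,1]$ and divide all valuations by $Z$. The densities then have the required form, with $\lambda=L/Z$.

Since $\Lambda=2.048\cdot10^{21}q^3$, the value of $\varepsilon$ in Theorem 2 satisfies $\varepsilon Z<\eta$. Every $\varepsilon$-EF allocation of the normalized instance is therefore $\eta$-EF for the valuations $U_i$. By Lemmas 6 and 7, $(\min\{e_v/N,1\})_v$ is a $1/8$-equilibrium, and it is computable from the allocation in polynomial time. Theorem A gives hardness. ∎

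*Proof of Corollary 3.* Apply Theorem 2 with $q=\lceil D_0/(D_0-1)\rceil$ and $\beta=1-1/D$. Normalization forces $(1-\beta)\lambda\le1$, so $\lambda\le D$. Moreover, $1/(1+n/D)\ge\frac12\min\{1,D/n\}$. This proves hardness.

For the algorithm, cut the cake into $n$ pieces of equal length. Each is worth at most $\min\{1,D/n\}$ to every agent, so any assignment works. ∎

*Proof of Corollary 5.* We apply the quantile discretization of [GHS20] and [KRS26] to Theorem 1. Let $Q=10^{24}(c+2)$. For each agent $i$ and each $j\in\{1,\dots,Q\}$, place a good at the leftmost point $y$ with $V_i([0,y])=(j-\frac12)/Q$. This good has value $1$ for agent $i$ and $0$ for all others. Order the goods by position, breaking ties arbitrarily.

Given a connected EF$c$ allocation, place each internal cake cut at the position of the last good before the corresponding bundle boundary, or at $0$ if there is none. If $j$ goods of agent $i$ precede that boundary, then the cut $y$ satisfies $|V_i([0,y])-j/Q|\le1/(2Q)$. So the value of each piece is within $1/Q$ of the value of its bundle divided by $Q$. With the same assignment, the envy is at most $(c+2)/Q=10^{-24}$. ∎

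## 4. Chores

**The upper bound.** We recall the chore version of the procedure of Dubins and Spanier [DS61]. Each remaining agent marks the longest prefix of the remaining cake that costs her at most $1/n$. The agent with the rightmost mark takes her prefix and leaves, and the last agent takes whatever remains.

Unless the cake runs out, every removed piece costs each remaining agent at least $1/n$. Hence every agent ends with cost at most $1/n$, and the allocation is $(1/n)$-EF.

**The instance for Theorem 4.** We use the same walk lemma with a different kind of home. Take $q=2$, $\sigma=-1$, $\eta=1/200$ and $w=B-10$. Thus $r=40$ and $B=3.2\cdot10^7$. Define colors, $b_h$, $c_h$, teams, $e_h$, $z$ and $x_h$ as in Section 3, with the following changes.

- Color $h$ has $K_h=N(10-b_h)$ agents. Note that $6c_h\le K_h\le12N$.
- The block of the cell $[a,a+B/2)$ is $[a,\,a+3B/2+21]$.
- Each home has length $40NB$. Its point at distance $yNB$ from its left end has *height* $y$.
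- An agent's cost density is $1$ on her block, $1+y/B$ at height $y$ of her home, and $2$ elsewhere.

Let $n'=\sum_hK_h$. Add $F=2Bn'/\eta$ *fillers*, agents whose cost density is $1$ everywhere. The homes and blocks cover an interval of length at most $7Bn'$. Extend it to the left to obtain a cake of length $Fw$. We make the densities piecewise constant at the end.

**Lemma 8.** *In every connected $\eta$-EF allocation for these costs, the cuts from the first one that is at least $0$ to the first one that is at least $T$ form a walk consistent with $z$.*

*Proof.* **Step 1: lengths.** Let $\ell\le w$ be the length of a shortest piece. A filler's piece has length at most $\ell+\eta$. Every other piece has length at most $2\ell+\eta\le2B$. Hence
$$Fw\le F(\ell+\eta)+2Bn'=F(\ell+2\eta).$$
So all lengths lie in $[w-2\eta,\,2B]$, and fillers own pieces of length at most $w+\eta$.

Let $t_h$ be the least cost, for agents of color $h$, of a piece contained in $H_h$. Every agent of color $h$ owns a piece of cost at most $t_h+\eta$. A piece $P\subseteq H_h$ whose midpoint has height $y$ costs these agents $|P|(1+y/B)$. Therefore
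$$\begin{aligned}
P\text{ is owned by a filler}&\ \Rightarrow\ t_h\le(w+\eta)(1+y/B)\le w+y+\eta,\\
P\text{ is owned by color }h&\ \Rightarrow\ t_h\ge(w-2\eta)(1+y/B)-\eta\ge w+y-4\eta .
\end{aligned} \tag{12}$$

**Step 2: locality.** Let $\mathcal B$ be the set of colors with $t_h>w+30$. For $h\in\mathcal B$, the part of $H_h$ of height at most $29$ contains at least $29N/2-2>K_h$ pieces. By (12), no filler owns one of them. No agent with a color outside $\mathcal B$ owns one either, since it would cost her at least $2(w-2\eta)>w+30+\eta$. Counting agents as in Lemma 7 shows that $\mathcal B$ is empty.

Every colored agent thus has cost at most $w+31$, so her piece meets her home or her block. All pieces have lengths in $[B-11,B+21]$. In particular, each block meets at most three pieces, and (9) and (10) hold with the same proofs.

Each team also has a member whose piece is contained in its home. That member has cost at least $t_h$, so
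$$\text{every piece costs every agent of color $h$ at least }t_h-\eta. \tag{13}$$

**Step 3: counting in a home.** Every piece contained in $H_h$ is owned by color $h$ or by a filler. Put $Y=t_h-w\in[-2\eta,30]$. By (12), color $h$ owns all such pieces with midpoint height below $Y-\eta$, and none with midpoint height above $Y+4\eta$.

For $0\le y\le31$, the number of pieces contained in $H_h$ with midpoint height below $y$, or at most $y$, lies between
$$\frac{yNB}{B+21}-2\qquad\text{and}\qquad\frac{yNB}{B-11}+1 .$$
Since $B=2N$, both bounds are within $400$ of $Ny$. Hence $|p_h/N-Y|\le4\eta+400/N$. By (9) and (10), $|p_h/N-(10-x_h)|\le7/N$. Combining these estimates gives
$$|t_h-(B-x_h)|\le5\eta. \tag{14}$$

**Step 4: the walk.** By (10) and (14), every piece costs its owner at most $B+4$, and so has length at most $B+4$. The cuts in the statement therefore form a walk.

Suppose that $P_j=[\theta_j,\theta_{j+1}]$ starts in a cell of color $h$. It lies in that cell's block, so (13) and (14) give $|P_j|\ge B-x_h-6\eta>B-4$. Its owner is therefore not a filler. If the owner has color $g$ and block $I$, then
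$$B-x_h-6\eta\le|P_j|\le|P_j|+|P_j\setminus I|\le B-x_g+6\eta. \tag{15}$$
This proves (W1) and shows that $|P_j\setminus I|\le8$.

If the owner's cell is $[a,a+B/2)$, it follows that $a-8\le\theta_j\le a+B/2+33$. So (8) holds, and (W3) follows as before. If $\theta_j$ is deep in $\alpha$, then $x_g=x_h=x(\alpha)$. Since $|P_j|=B-d_j$ and $6\eta=0.03$, inequality (15) gives (W2). ∎

*Proof of Theorem 4.* Divide each home into intervals of length $\eta/8$. On each of them, replace the affine density by one with the same integral that equals $2$ on an initial part and $1$ on the rest. The resulting densities are rational, take values in $\{1,2\}$, and have $O(1)$ breakpoints.

The cost of any interval changes by at most $\eta/4$. So an $(\eta/2)$-EF allocation for the new costs is $\eta$-EF for the old ones.

There are $n=F+n'$ agents, a number linear in the number of players. Each has total cost at most $2Fw\le2Bn$. After normalization, envy at most $10^{-11}/n$ corresponds to unnormalized envy at most $2B\cdot10^{-11}<\eta/2$. Lemmas 6 and 8 then give a $1/8$-equilibrium, and Theorem A gives hardness. ∎

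## 5. What remains open

Our results determine the order of magnitude of the envy achievable in polynomial time, assuming $\mathrm{PPAD}\not\subseteq\mathrm{FP}$. The constants are very small, and we have not optimized them. For general additive valuations of goods, the exact threshold lies between $10^{-24}$ and $1/4$.

Our chore instances have a constant number of breakpoints, but more than the six in [KRS26], and their density values are not common to all agents. We also do not settle the case of one interval per agent, or the question in [KRS26] about pairwise disjoint supports of three intervals each.
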